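# A nontrivial elementary embedding from HOD to HOD

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamkins, Kirmayer and Perlmutter asked whether a nontrivial elementary embedding $j:\mathrm{HOD}\to\mathrm{HOD}$ is consistent with Gödel–Bernays set theory with choice (NGBC). We show that it is, relative to a hod pair whose large cardinals lie below a Woodin limit of Woodin cardinals. In the same model, $\omega_1$ is a HOD-Berkeley cardinal.

## 1. Introduction

There is no nontrivial elementary embedding from $V$ to $V$ (Kunen), from $V$ to HOD (Woodin), or from HOD to $V$. Nor is there a *definable* one from HOD to HOD. These results appear in [HKP], which closes with two main questions. Does Kunen's theorem need choice? Can there be any nontrivial elementary $j:\mathrm{HOD}\to\mathrm{HOD}$? We answer the second.

To my knowledge, the best previous results are the following.

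* Full embeddings of HOD came only from hypotheses contradicting choice, such as Reinhardt cardinals.
* Goldberg [G] refuted them from a strongly compact cardinal together with the HOD Hypothesis.
* Exacting and cover exacting cardinals give embeddings of bounded parts of HOD. They are consistent relative to $I_2$ [ABGL, BG].
* Blue and Sargsyan [BS] proved that $\omega_1$ is $\Theta$-Berkeley under $\mathsf{AD}^+$, and obtained a ZFC model in which it is $(\mathrm{OD},\omega_3)$-Berkeley. They describe forcing a full HOD-Berkeley cardinal as a hard problem.
* Blue, Larson and Sargsyan [BLS2] forced choice over a minimal Nairian model, making every uncountable regular cardinal $\omega$-strongly measurable in HOD.

**Theorem.** *Assume $\mathsf{AD}^+$. Let $(P,\Sigma)$ be a least branch hod pair with scope HC and Suslin co-Suslin strategy. Suppose $P$ satisfies ZFC and has a measurable limit of Woodin cardinals $\delta$ such that $P|\delta$ has a strong limit of strong cardinals.*

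*Then in a forcing extension there is a transitive model $(W,\mathcal C)$ of NGBC with the following property. For all $a\in\mathrm{OD}^W$ and $\zeta<\omega_1^W$ there is $j:\mathrm{OD}^W\to\mathrm{OD}^W$ in $\mathcal C$ such that $j(a)=a$, $\zeta<\operatorname{crit}(j)<\omega_1^W$, and*
$$W\models\varphi(\vec x)\iff W\models\varphi(j(\vec x))$$
*for all formulas $\varphi$ and all $\vec x\in\mathrm{OD}^W$.*

In particular, $j$ restricts to a nontrivial elementary embedding of $\mathrm{HOD}^W$ into itself. Taking $a$ to be any transitive set in HOD shows that $W\models\mathsf{ZFC}+{}$"$\omega_1$ is HOD-Berkeley".

Any hod pair with a Woodin limit of Woodin cardinals has an initial segment satisfying the hypothesis. Sargsyan has announced that such pairs are consistent relative to a measurable cardinal above a Woodin limit of Woodin cardinals (see [GS, BLS1]). That announcement is not used below.

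**Outline.** Let $M$ be the direct limit of the iterates of $P$. As in [BS], shifting a critical sequence gives a countable strategy-preserving partial embedding of $M$. The difficulty is to extend it *inside* a model whose HOD lies in $M$. We build such a model $W$, containing the bounded countable sequences from an initial segment of $M$. It sees only bounded fragments of the strategies. Sections 3 and 4 show that it can nevertheless recognize strategy-preserving maps, and that suitable increasing unions of them preserve strategies. So $W$ can extend the shift by transfinite recursion. Section 5 adapts the method of Nairian models [BLS1, BLS2] to the taller model needed here.

## 2. Background

Work under $\mathsf{AD}^+$. A *pair* is a least branch hod pair with scope HC whose premouse satisfies ZFC [St]. We write $Q$ for a pair and $\Sigma_Q$ for its strategy. Different pairs can have the same premouse. A *morphism* $\sigma:Q\to R$ is an elementary map with $\Sigma_Q=\Sigma_R^\sigma$. Inequalities between maps are pointwise on ordinals.

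We use Jensen indexing, and normal trees are $\lambda$-tight. An *iterate* $R$ of $Q$ is the last pair of a countable stack whose main branch does not drop; the iteration map is $\pi_{Q,R}$. A stack is *above $\alpha$* if all its critical points are at least $\alpha$. If $\beta$ is inaccessible in $Q$, then $Q|\beta$ is a pair, and stacks on it are the stacks on $Q$ *based on* $Q|\beta$.

Large cardinal properties are witnessed by the extender sequence. Thus $\mu$ is *${<}\alpha$-strong* if total extenders with critical point $\mu$ are indexed cofinally in $\alpha$.

We use the theory of mouse pairs in the following forms.

**(B1) Comparison** [St]. Pullbacks of pairs are pairs. Iteration maps and copy maps are morphisms. Pairs can be compared. The Dodd–Jensen lemma (DJ) holds: if $R$ is an iterate of $Q$ and $\sigma:Q\to S\trianglelefteq R$ is a morphism, then $S=R$ and $\pi_{Q,R}\le\sigma$.

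**(B2) Full normalization** [SS, Sch]. The last model of a stack is the last model of a unique normal tree, with the same branch embedding. Tail strategies, including those for initial segments, depend only on the model (*positionality*). Hence two iterates of one pair reach a common iterate by least extender disagreement.

**(B3) Minimal copying.** Let $\sigma:Q\to S$ be a morphism such that $S$ is generated by $\operatorname{ran}\sigma$ and $\sigma(\alpha)$. Let $R$ be an iterate of $Q$ above the cardinal $\alpha$. Write $\sigma^R:R\to\mathrm{Ult}(R,\sigma)$ for the ultrapower by the extender derived from $\sigma\restriction\mathcal P(\alpha)$. Then $\mathrm{Ult}(R,\sigma)$ is an iterate of $S$ above $\sigma(\alpha)$, the map $\sigma^R$ is a morphism, and the square commutes. A tree based on $Q|\beta$ copies to one based on $S|\sigma(\beta)$.

This is the form in which we use very strong hull condensation [SS, §4]; compare the minimal copies of [BLS1]. The copied exit extenders are the last extenders of $\mathrm{Ult}_0(M_\xi|\mathrm{lh}(E_\xi),\sigma)$. Condensation along the dropdown sequence puts them on the copied models' sequences, and the factor maps form a weak tree embedding into the ordinary copy. The construction is usually written for one short extender. It applies to the derived extender because its space, $\alpha$, lies below all the projecta involved.

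**(B4) Self-iterability** [St, §11.1]. Below a limit of Woodin cardinals, iterates uniformly define their strategies on initial segments in their generic extensions. We also use Woodin's genericity iterations.

**(B5) Initial segments.** Let $\alpha$ be a limit cardinal and $E$ an extender on the sequence with $\operatorname{crit}(E)<\alpha<\mathrm{lh}(E)$. Then $\operatorname{crit}(E)$ is ${<}\alpha$-strong in each of these cases:

1. $E$ belongs to the model.
2. $E$ has a generator $\ge\alpha$, and the model was reached by a normal tree whose extenders have all generators below $\alpha$. Here $\alpha$ need only be a limit cardinal of the level indexing $E$.

These follow from condensation and the Mitchell–Steel initial segment condition for sound levels; see [St, ST, FNS].

## 3. The direct limit

Take $\delta$ least as in the theorem. *Strong* means ${<}\delta$-strong, and $\Omega$ is the least strong limit of strong cardinals. We use $\delta$ and $\Omega$ for the corresponding cardinals of any model elementarily equivalent to $P$. If $\mu$ is ${<}\kappa$-strong and $\kappa$ is strong, then $\mu$ is strong. Each strong $\kappa<\Omega$ is definable from a smaller ordinal.

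Let $M$ be the direct limit of all pairs having a common iterate with $P$. Let $\pi_Q:Q\to M$ be the limit maps and $X_Q=\operatorname{ran}\pi_Q$. The system is countably directed. Let $\mathcal F$ consist of those $Q$ with $X_P\subseteq X_Q$. Each has a canonical embedding from $P$, and a morphism is *over $P$* if it commutes with these.

Hulls are taken in $M$ unless otherwise indicated. Put
$$K(u)=\mathrm{Hull}(X_P\cup u).$$

An elementary map $\tau$ from a countable premouse into $M$, or into $M|\gamma$ for $\gamma$ inaccessible, factors through some $\pi_R$. It therefore induces a pullback strategy $\Sigma^\tau$. In the second case we call $\Sigma^\tau$ *local*. Since $\Sigma_Q=\Sigma^{\pi_Q}$, a pair is determined by its limit map. If $\tau:Q\to M$ and $X_P\subseteq\operatorname{ran}\tau$, then comparison and DJ show that the pair $(Q,\Sigma^\tau)$ is in $\mathcal F$, and its limit map agrees with $\tau$ on $\tau^{-1}[X_P]$.

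A *cut* is a limit cardinal $\alpha\le\Omega$ such that every ${<}\alpha$-strong $\mu<\alpha$ is strong. For $\alpha<\Omega$, let $\alpha^*$ be the least inaccessible cut above $\alpha$.

The cuts form a closed set containing the strong cardinals $\le\Omega$, and they are club in each inaccessible cut. Consequently $\alpha^*$ is not Mahlo, iteration maps are continuous at it, and $(\alpha,\alpha^*]$ contains no strong cardinal. If $\alpha$ is strong, $\alpha^*$ is the next inaccessible.

**Lemma 1.** *If $E$ is used in a normal tree leading to an iterate $T\in\mathcal F$, then $\operatorname{crit}(E)$ is not a strong cardinal of $T$ below $\Omega$.*

*Proof.* Suppose $\mu=\operatorname{crit}(E)$ is one. We have $T|\mu\prec T|\lambda(E)$, so $\lambda(E)\le\delta$ by minimality of $\delta$. Thus $\mu$ is ${<}\lambda(E)$-strong. By elementarity $\mu$ is a limit of ${<}\mu$-strong cardinals. These are strong, contradicting $\mu<\Omega$. ∎

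**Lemma 2 (Splitting).** *Let $R$ be an iterate of $Q\in\mathcal F$, and let $\alpha$ be a cut of $R$.*

*(a) If $R'$ is another iterate of $Q$, $R'|\alpha=R|\alpha$, and $\alpha$ is a cut of $R'$, then their comparison is above $\alpha$. Hence $\pi_R$ and $\pi_{R'}$ agree on $R|\alpha$.*

*(b) Let $k:H\to R$ uncollapse $\mathrm{Hull}^R(\operatorname{ran}\pi_{Q,R}\cup\alpha)$. Then $H$ is an iterate of $Q$ and $\pi_H=\pi_Rk$. The comparison of $H$ with $R$ is above $\alpha$ and fixes $\alpha$ on the $R$ side.*

*(c) If $\alpha<\Omega$ is strong, then $R|\alpha^*\subseteq\operatorname{ran}k$.*

*Proof.* We induct on $\alpha$.

(a) Otherwise let $\mu<\alpha$ be the least critical point used on either side. By (B5), $\mu$ is ${<}\alpha$-strong, so it is strong in $R$ and $R'$. By Lemma 1 it is not strong in the common iterate. So both main branches have critical point $\mu$. Their embeddings commute with the maps from $Q$. By (c) at $\mu$, their first extenders are compatible, which is impossible in a comparison.

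(b) Let $\mathcal T$ be the normal tree from $Q$ to $R$, with models $M_\zeta$ and extenders $E_\zeta$. Let $\xi$ be least with $\lambda(E_\xi)>\alpha$; if there is none, $H=R$. Call $E_\zeta$ *low* if $\zeta\ge\xi$ and $\operatorname{crit}(E_\zeta)<\alpha$. By Lemma 1 its critical point is then not ${<}\alpha$-strong. A branch uses at most one low extender.

Call a normal tree *short* if it extends $\mathcal T\restriction(\xi+1)$ by finitely many extenders, all with generators below $\alpha$. We claim that for each low $E_\zeta$, some short tree has last extender $G$ with $G\restriction\alpha=E_\zeta\restriction\alpha$. By (B5)(2), it suffices to find such a $G$ which is a legal next extender for a short tree.

Induct on $\zeta$. For $\zeta=\xi$, take $E_\xi$. Suppose $\zeta>\xi$. Since $\alpha$ is a cardinal in every $M_\eta$ with $\eta>\xi$, (B5)(1) shows that $E_\zeta$ is the last extender of $M_\zeta$, and that the branch to $\zeta$ never drops to a proper segment of such an $M_\eta$. There are two cases.

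* The branch uses no low extender. Then it passes through $\xi$, and $E_\zeta$ is the image of an extender $G$ of $M_\xi$ under a map with critical point at least $\alpha$.
* It uses a low $E_\eta$, applied to $M^*$. By induction, some short tree has last model $\mathrm{Ult}(M^*,E_\eta\restriction\alpha)$. This embeds into $M_\zeta$ by a map which is the identity on $\alpha$. Let $G$ be its last extender.

This proves the claim. If the main branch of $\mathcal T$ uses a low extender, $H$ is the last model of the corresponding short tree. Otherwise $H=M_\xi$.

Now $\alpha$ is a cut of $H$, so (a) gives comparison maps $i:H\to T$ and $i':R\to T$ above $\alpha$. We have $i=i'k$, since these agree on the generators of $H$. For $A\subseteq\alpha$ it follows that $i(A)\cap i'(\alpha)=i'(A)$. If $i'$ moved $\alpha$, the first extenders on the two branches would be compatible.

(c) Here $k(\alpha)=\alpha$, so neither side moves $\alpha$. There are no measurables in $(\alpha,\alpha^*]$, so $i$, $i'$ and $k$ are the identity below $\alpha^*$. ∎

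Let $\alpha=\pi_T(\bar\alpha)$ be a cut of $M$. Say an iterate $T$ of $Q$ is *split at $\alpha$ over $Q$* if it is an iterate above $\bar\alpha$ of its *low part* $H$, where
$$X_H=\mathrm{Hull}(X_Q\cup(X_T\cap\alpha)).$$
We omit "over $P$". By (b), every countable subset of $M$ lies in such an $X_T$, and every countable subset of $\mathrm{Hull}(X_Q\cup\alpha)$ lies in such an $X_H$. By (c),
$$M|\kappa^*\subseteq K(\kappa)\quad\text{for strong }\kappa<\Omega.\tag{1}$$
By elementarity, the corresponding statement holds in every member of $\mathcal F$.

**Lemma 3 (Amalgamation).** *Let $Q,Q_1$ be iterates of $P$. Let $R$ be an iterate of $Q$ above $\bar\beta$, where $\beta=\pi_R(\bar\beta)$ is a cut. Suppose $X_Q\subseteq X_{Q_1}\subseteq\mathrm{Hull}(X_Q\cup\beta)$. Put $\iota=\pi_{Q_1}^{-1}\pi_Q$ and $R_1=\mathrm{Ult}(R,\iota)$. Then*
$$\pi_{R_1}\iota^R=\pi_R,\qquad X_{R_1}=\mathrm{Hull}(X_R\cup X_{Q_1}).$$

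*Proof.* Take a common iterate $T$ of $R$ and $Q_1$, and let $v=X_T\cap\beta$. By Lemma 2, the hulls of $X_Q\cup v$ and $X_R\cup v$ are $X_{Q_2}$ and $X_{R_2}$ for iterates $Q_2,R_2$. For $A\subseteq\bar\beta$ we have $\pi_Q(A)\cap\beta=\pi_R(A)$. So $R_2$ is the ultrapower of $R$ by the map $Q\to Q_2$. By positionality, it has the strategy given by (B3).

Thus $\pi_{R_2}^{-1}\pi_R$ factors into morphisms $R\to R_1\to R_2$. Applying DJ twice gives $\pi_R\le\pi_{R_1}\iota^R\le\pi_R$. The second assertion follows because $R_1$ is an iterate of $Q_1$ above $\iota(\bar\beta)$. ∎

Consider embeddings $\tau,\tau'$ of one countable premouse into inaccessible levels of $M$. They are *equivalent over $\xi$* if, for every countable $v\subseteq\xi$, the rule
$$\tau(f)(b)\mapsto\tau'(f)(b)\qquad(b\in v^{<\omega})$$
is an isomorphism between the hulls they generate with $v$, and these hulls induce the same local strategy.

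**Lemma 4 (Local minimality).** *Let $\alpha$ be a non-strong cut of $Q\in\mathcal F$. Let $\tau:Q|\alpha^*\to M|\xi^*$ be elementary, where $\xi=\tau(\alpha)\le\pi_Q(\alpha)$ is a cut. If $\tau$ is equivalent over $\xi$ to $\pi_Q\restriction Q|\alpha^*$, then $\tau\ge\pi_Q\restriction Q|\alpha^*$.*

*Proof.* Take $T$ split at $\xi=\pi_T(\bar\xi)$ over $Q$, with $\operatorname{ran}\tau\subseteq X_T$. Let $H$ be its low part and $L=H|\pi_{Q,H}(\alpha^*)$. Equivalence gives $\pi_{Q,H}(\alpha)=\bar\xi$ and a morphism $\tau':L\to T|\bar\xi^*$ with $\pi_T\tau'\pi_{Q,H}=\tau$.

No extender of $H$ with critical point in $[\bar\xi,o(L))$ is indexed above $o(L)$, and $o(L)$ is not measurable. So the tree from $H$ to $T$ is a non-dropping tree on $L$, with last model $L'\trianglelefteq T$, followed by a tree above $o(L')$. Since $o(L')$ is an inaccessible cut, $T|\bar\xi^*\trianglelefteq L'$. By DJ for $L$, we get $\tau'\ge\pi_{H,T}\restriction L$. ∎

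**Lemma 5 (End extensions).** *Let $\sigma:Q\to R$ be a morphism over $P$ in $\mathcal F$. If $\gamma<\Omega$ is an inaccessible cut of $Q$ and $\sigma\restriction(\gamma+1)$ is the identity, then $\pi_Q=\pi_R$ on $\gamma$.*

*Proof.* Among all counterexamples $(\sigma,\gamma,a)$, minimize $\pi_Q(a)$. By DJ, $\pi_Q(a)<\pi_R(a)$. Let $\alpha$ be the largest cut $\le a$. It is not strong, by (1) and minimality. Put $\xi=\pi_Q(\alpha)$.

Fix a countable $v\subseteq\xi$, and an iterate $H$ of $Q$ with $v\subseteq X_H\subseteq\mathrm{Hull}(X_Q\cup\xi)$. Copy its tree by $\sigma$, obtaining $h:H\to R'$. Let $B$ collapse the hull of $\operatorname{ran}h\cup\operatorname{ran}\pi_{R,R'}$, with the pullback strategy. We get morphisms $\sigma':H\to B$ and $i:R\to B$. By DJ twice, $\pi_Bi=\pi_R$.

Every element of $B$ has the form $i(f)(\sigma'(b))$, with $b\in\pi_{Q,H}(\alpha)^{<\omega}$. The functions $\alpha^{<\omega}\to\gamma+1$ in $R$ belong to $Q$ and are fixed by $\sigma$. So $\sigma'$ is the identity through $\pi_{Q,H}(\gamma)$. By minimality, $\pi_B=\pi_H$ below $\pi_{Q,H}(\alpha)$.

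As $v$ was arbitrary, the restrictions of $\pi_Q$ and $\pi_R$ to $Q|\alpha^*$ are equivalent over $\xi$. Lemma 4, applied to $R$, gives $\pi_Q(a)\ge\pi_R(a)$, a contradiction. ∎

Write $R^{(\eta)}$ for the $\eta$th iterate of $R$ by the order zero measure on $\delta$. A stack is *bounded* if it is based on a level below $\delta$. Bounded stacks commute with this linear iteration.

**Lemma 6 (Exhaustion).** *Let $R,R'$ be iterates of $P$. For all large countable $\eta$, the pairs $R^{(\eta)}$ and $R'^{(\eta)}$ have bounded iterates $S,S'$ with $S|\Omega=S'|\Omega$.*

*Proof.* Compare $R^{(\omega_1)}$ and $R'^{(\omega_1)}$ as long as the extenders have countable length. Measurability of $\omega_1$ supplies branches at stage $\omega_1$. If the process stops earlier, neither side drops, by (B2), and we are done.

Call a side *wild* if a tail of its main branch sends a countable ordinal to $\omega_1$. A dropping side is wild. The usual termination argument shows that the sides are not both wild. If neither is, the common value of $\Omega$ is countable, and countable initial segments of the trees give $S$ and $S'$.

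Suppose then that only the second side is wild. Reflect to a suitable countable $\eta$, obtaining models $S,S'$ reached from $P$, with $S|\eta=S'|\eta$. The first is an iterate with $\delta^S=\eta$. Both have a total extender with critical point $\eta$. If the second side does not drop, then $\eta<\delta^{S'}$, contradicting minimality of $\delta$. So it drops.

Each model is generated by $\eta$ together with the range of its branch embedding since the last drop. Moreover, for cofinally many $\eta_0<\eta$, the hull of that range and $\eta_0$ meets $\eta$ in $\eta_0$.

Consider the normal tree from $P$ to either model. By generation, the critical points on its main branch are below $\eta$. Suppose that branch uses $G$ with $\lambda(G)\ge\eta$.

* If $\lambda(G)>\eta$, the extender on $\eta$ is not the model's last extender, so $\eta$ is measurable below $\lambda(G)$. The defining property of $\delta$ then reflects below $\operatorname{crit}(G)$.
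* If $\lambda(G)=\eta$, the points $\eta_0$ give whole proper initial segments of $G$. By the Jensen initial segment condition, $S|\eta$ has a superstrong cardinal.

Both contradict minimality of $\delta$. So both normal trees use only extenders of length below $\eta$. They are determined by $S|\eta$ and hence equal, although only one drops. ∎

## 4. Strategy-preserving maps

A *map* on $u\subseteq\Omega$ is an elementary $e:K(u)\to M$ fixing $X_P$ pointwise. We identify it with $e\restriction u$. It is *good* if $\Sigma^{e\tau}=\Sigma^\tau$ whenever $\tau$ uncollapses a countable elementary submodel of its domain. It is *locally good* if this holds for local strategies below $\Omega$.

We allow maps in generic extensions, provided their restrictions to countable sets of $V$ lie in $V$. Countability and cofinality refer to $V$.

If $X_Q\subseteq\operatorname{dom}e$, let $Q^e\in\mathcal F$ be the premouse of $Q$ with the strategy $\Sigma^{e\pi_Q}$. The limit maps of $Q$ and $Q^e$ agree on the copy of $P$.

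**Lemma 7 (Unions).** *Let $\alpha$ be a limit of inaccessible cuts. A map on $\alpha$ is good if its restriction to each smaller ordinal is good.*

*Proof.* Let $T$ be split at $\alpha=\pi_T(\bar\alpha)$, with low part $Q$. Given inaccessible cuts $\gamma<\gamma'<\bar\alpha$ of $T$, let $H$ be the hull of Lemma 2(b) at $\gamma'$. The natural map $H\to Q$ is a morphism into $Q$. By hypothesis it is also a morphism into $Q^e$. Lemma 5 gives $\pi_Q=\pi_H=\pi_{Q^e}$ on $\gamma$.

Since $Q$ is generated by $\bar\alpha$ and the copy of $P$, we get $\pi_Q=\pi_{Q^e}$. Thus $Q=Q^e$, and such $X_Q$ are cofinal in $K(\alpha)$. ∎

For strong $\kappa<\Omega$, a *$\kappa$-system* is a set of locally good maps on countable subsets of $\kappa$, in which each member extends to a member covering any given countable subset of $\kappa$.

**Lemma 8 (Recognition).** *Every member of a $\kappa$-system is good.*

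*Proof.* Consider configurations consisting of

* a member $g$ of the system;
* an iterate $Q$ of $P$ with $\kappa=\pi_Q(\bar\kappa)$ and $X_Q\subseteq\operatorname{dom}g$;
* a non-dropping stack $\mathcal U$ on $Q$, based on a level below $\bar\kappa$.

By local goodness, $\mathcal U$ is also a stack on $Q^g$. Its two last pairs $R$ and $\tilde R$ have the same premouse, and the same local strategies below the image of $\bar\kappa$. We claim that $\pi_R=\pi_{\tilde R}$ below that image. For trivial $\mathcal U$ this gives $Q=Q^g$, which proves the lemma.

Choose a counterexample $a$, over all configurations, minimizing $\min(\pi_R(a),\pi_{\tilde R}(a))$. Let $\alpha$ be the largest cut $\le a$. By (1) it is not strong. Let $\xi$ be the smaller of its two images, and fix a countable $v\subseteq\xi$. Choose an inaccessible cut $\gamma<\bar\kappa$ of $Q$ such that $\mathcal U$ is based on $Q|\gamma$ and $a<\pi_{Q,R}(\gamma)$.

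By Lemmas 6 and 2(a), $\mathcal U$ extends to a stack $\mathcal U'$, based on some $Q^{(\eta)}|\beta$ with $\beta<\delta$, whose last pair has $v$ in the range of its limit map. Apply to $Q^{(\eta)}$ an extender with critical point $\bar\kappa$ and index above $\beta^+$. Let $Q'$ be the hull over $Q$, as in Lemma 2(b), at the image of $\bar\kappa$. Then
$$X_{Q'}\subseteq K(\kappa),\qquad Q'|\beta=Q^{(\eta)}|\beta,\qquad \operatorname{crit}(\pi_{Q,Q'})=\bar\kappa,\qquad \pi_{Q,Q'}(\bar\kappa)>\beta.$$

Extend $g$ to $g'$ in the system with $X_{Q'}\subseteq\operatorname{dom}g'$. Then $(g',Q',\mathcal U')$ is a configuration, with last pairs $R'$ and $\tilde R'$. Lemma 2(a), at the image of $\gamma$, gives $v\subseteq X_{R'}$. By minimality, $\pi_{R'}$ and $\pi_{\tilde R'}$ agree on the preimage of $v$.

The map $\pi_{Q,Q'}$ is also a morphism $Q^g\to Q'^{g'}$. Copy $\mathcal U$ along it on both sides, and apply Lemma 5 to the copy maps. With $i$ the embedding given by the rest of $\mathcal U'$, we obtain
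$$\pi_R=\pi_{R'}i\quad\text{and}\quad\pi_{\tilde R}=\pi_{\tilde R'}i\quad\text{on }R|\alpha^*.$$
As $v$ was arbitrary, these restrictions of $\pi_R$ and $\pi_{\tilde R}$ are equivalent over $\xi$. Lemma 4 first shows that both send $\alpha$ to $\xi$. It then applies in both directions and shows that they are equal, a contradiction. ∎

Let $e$ be good on $\alpha<\Omega$, a limit of cuts. Then $\alpha'=\sup e[\alpha]$ is a cut. A *frame* for $e$ is a tuple $(Q,R,S,\beta)$ of three iterates of $P$ and a cut $\beta=\pi_R(\bar\beta)\ge\alpha$, such that
$$X_Q\subseteq K(\alpha),\qquad e[X_Q]\subseteq X_S\subseteq K(\alpha'),$$
and $R$ is an iterate of $Q$ above $\bar\beta$.

Put $\sigma=\pi_S^{-1}e\pi_Q$ and $R'=\mathrm{Ult}(R,\sigma)$. By (B3), the *frame map*
$$h=\pi_{R'}\sigma^R\pi_R^{-1}:X_R\to M$$
preserves strategies and extends $e\restriction X_Q$. The frame is *tight* if $h(\beta)\ge\alpha'$. By Lemma 2, there are frames with $\beta=\alpha$ in which $X_R$ and $X_S$ cover any given countable subsets of $M$ and $K(\alpha')$.

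**Lemma 9 (Extension).** *If $e$ has a tight frame with $\beta=\alpha$, then $e$ extends to an elementary strategy-preserving $e^+:M\to M$ which extends the map of every tight frame.*

*Proof.* Let $(Q,R,S,\beta)$ be tight. Let $(Q_1,R_1,S_1,\alpha)$ be a frame in which $Q_1$ is the low part of $R_1$, with $X_R\subseteq X_{R_1}$ and $X_S\subseteq X_{S_1}$. We show that $h\subseteq h_1$.

Let $\iota:Q\to Q_1$ and $\iota':S\to S_1$ be the natural maps, and put $R^-=\mathrm{Ult}(R,\iota)$. Since $\sigma_1\iota=\iota'\sigma$,
$$\mathrm{Ult}(R^-,\sigma_1)=\mathrm{Ult}(R',\iota').$$
Apply Lemma 3 to $(Q,R,Q_1)$ and to $(S,R',S_1)$. Tightness gives the hypothesis of the second application. It follows that the map defined from $R^-$ and $\sigma_1$ extends $h$.

By Lemma 2(a), $R^-$ and $R_1$ have a common iterate $R_2$ above $\pi_{R_1}^{-1}(\alpha)$. By (B3), the map defined from $R_2$ and $\sigma_1$ extends both the preceding map and $h_1$. So $h\subseteq h_1$.

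Thus all sufficiently large frames of this kind are tight, and any two tight frame maps have a common extension among them. Let $e^+$ be their union. ∎

## 5. A model of choice

A *code* is a sequence $t:\omega\to M|\Omega$. Codes are bounded, because $\Omega$ is measurable in every iterate.

For $\eta<\Omega$ inaccessible in $M$, let $\mathcal A_\eta$ be a canonical transitive set coding the premouse $M|\eta$, all its $\omega$-sequences, and the local strategies of countable hulls of its inaccessible levels. Put
$$N_\eta=L_\eta(\mathcal A_\eta),\qquad N=\bigcup_\eta N_\eta,\qquad \mathcal N=(N,\in,\langle\mathcal A_\eta\rangle).$$
There is a surjection $c$ from the codes onto $N$, definable in $\mathcal N$, under which $N_\eta$ is covered by codes below the next inaccessible. So $N$ is closed under $\omega$-sequences and satisfies DC.

Let $\vec A=\langle A_n:n<\omega\rangle$ enumerate the subsets of $M|\Omega$ belonging to $X_P$. The structure $\mathcal N^+=(\mathcal N,\vec A)$ is amenable, and it defines the class of countable locally good maps.

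For an iterate $Q$ of $P$ and inaccessible $\beta<\delta$, let $\mathrm{Sp}(Q,\beta)$ be the set of codes $\pi_R\circ x$, where $R$ is an iterate of $Q$ based on $Q|\beta$ and $x:\omega\to R|\pi_{Q,R}(\min(\beta,\Omega))$.

### Local iterations are definable

For countable $y\prec M|\gamma$, with $\gamma<\Omega$ inaccessible, let $\tau_y:L_y\to M|\gamma$ be the uncollapse, and give $L_y$ its local strategy. Write $y[v]=\mathrm{Hull}^{M|\gamma}(y\cup v)$, and let $\sigma_v:L_y\to L_{y[v]}$ be the natural morphism.

Let $i:L_y\to L$ be an iteration above $\alpha$, and let $\beta>\alpha$ be an inaccessible of $L$ or its height. A *realization* of $(y,L,\alpha,\beta)$ is an elementary $\tau:L|\beta\to M|\xi^*$ with the following properties.

* $\xi=\tau(\alpha)\le\tau_y(\alpha)$ is a cut, and $\tau i\subseteq\tau_y$.
* For each countable $v\subseteq\xi$, the rule
$$\sigma_v^L(f)(\tau_{y[v]}^{-1}(b))\mapsto\tau(f)(b)\qquad(b\in v^{<\omega})$$
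defines a strategy-preserving embedding of $\mathrm{Ult}(L|\beta,\sigma_v)$ into $M|\xi^*$.

The *least* realization, if it exists, is the pointwise least among those with least $\xi$. All of this is definable in $\mathcal N$.

**Lemma 10.** *Let $Q$ be an iterate of $P$, let $\bar\gamma<\Omega$ be an inaccessible cut of $Q$, and put $\gamma=\pi_Q(\bar\gamma)$ and $y=X_Q\cap M|\gamma$.*

*(a) Let $T$ be an iterate of $Q$ above $\alpha$, based on $Q|\bar\gamma$, where $\alpha<\bar\gamma$ is a non-strong cut of $T$. Then $\pi_T\restriction T|\alpha^*$ is the least realization of $(y,T|\pi_{Q,T}(\bar\gamma),\alpha,\alpha^*)$.*

*(b) There is a fixed partial function $D$, definable in $\mathcal N$, such that every member of $\mathrm{Sp}(Q,\bar\gamma)$ is $D(y,\gamma,x)$ for a real $x$.*

*Proof.* (a) Lemma 3 verifies the definition for cofinally many $v$, and (B3) passes it to smaller $v$. Any realization with $\tau(\alpha)\le\pi_T(\alpha)$ is equivalent to this one over $\tau(\alpha)$. Apply Lemma 4.

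(b) Let $R$ be an iterate based on $Q|\bar\gamma$. We recover $\pi_R$ below the image of $\bar\gamma$ by recursion on the cuts $\alpha$ of $R$. Given $\pi_R\restriction\alpha$ and $y$, we know $X_H\cap M|\gamma$, where $H$ is the hull over $Q$ at $\alpha$. If $\alpha$ is strong, Lemma 2(c) gives $\pi_R\restriction\alpha^*$.

Otherwise let $T$ result from comparing $H$ with $R$. Both are iterates based on $Q|\bar\gamma$, so their comparison is based on the images of that level. Part (a), applied to $H$, gives $\pi_T\restriction\alpha^*$, and hence $\pi_R\restriction\alpha^*$. One real codes all the countable models and trees used. ∎

### Capturing truth in $\mathcal N$

**Lemma 11.** *For each iterate $Q$ of $P$ there is, in $V^{\mathrm{Col}(\omega,\mathbb R)}$, an elementary $Q\to Q^*$ which is the identity on $Q|\delta$, with the following properties. The model $Q^*$ is transitive, and $\mathbb R^V$ is the set of reals of a symmetric collapse $Q^*(\mathbb R)$ below $\delta$. Formulas independent of $Q$ define in $Q^*(\mathbb R)$*

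* *the structure $\mathcal N$;*
* *$\pi_Q(a)$ from $a$, for $a\in Q$ with $a\subseteq Q|\Omega$;*
* *$\mathrm{Sp}(Q,\beta)$ from $\beta$.*

*Proof.* Build iterates $Q=Q_0\to Q_1\to\cdots$, following a generic enumeration of the reals. At step $n$, first iterate the measure on $\delta$ far enough to satisfy one instance of Lemma 6. Then make the $n$th real generic over the previous collapse extension, using a Woodin cardinal below $\delta$ and working above everything used so far.

By bookkeeping, every instance involving a bounded iterate of some $Q_n$ and either another such iterate or an arbitrary iterate of $P$ is handled. The direct limit $Q^*$ embeds into $M$. As usual, the successive collapse generics exhibit $\mathbb R^V$ as its symmetric reals.

By (B4), $Q^*(\mathbb R)$ defines the set of countable bounded non-dropping stacks $\mathcal U$ on $Q^*$. Each is a stack on $Q_n$ for large $n$. By Lemma 2(a), the limit map $\pi_{\mathcal U}$ of its last pair, restricted below $\Omega$, does not depend on $n$.

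The ranges of these maps cover every code. Any two stacks have extensions whose last models agree up to $\Omega$, and by Lemma 2(a) these extensions compute the relations between values of the two maps. So $Q^*(\mathbb R)$ defines $M|\Omega$, the maps $\pi_{\mathcal U}$, all codes, and all local strategies. Finally, $\pi_{\mathcal U}(b)\in\pi_Q(a)$ if and only if $b\in i^{\mathcal U}(a)$. ∎

By homogeneity of the collapse, the theory of $\mathcal N$ with ordinal parameters is uniformly first-order over the iterates. Hence it is definable without parameters in $M$:
$$\mathrm{Th}(\mathcal N,\xi)_{\xi<\Omega}\in X_P.\tag{2}$$

Say a set $B$ of codes is *$\Phi$-invariant from* a code $t$ if, in every $Q^*(\mathbb R)$, the formula $\Phi$ defines $B$ from $t$ and $\vec A$. The formula may refer to $Q^*$. A single $\Phi$ covers all sets definable in $\mathcal N^+$.

**Lemma 12.** *Fix $\Phi$.*

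*(a) There is an inaccessible $\beta_0\in(\Omega,\delta)$ of $P$ with this property. If $Q$ is an iterate of $P$ and $\operatorname{ran}t\subseteq X_Q$, then every nonempty set $\Phi$-invariant from $t$ meets $\mathrm{Sp}(Q,\pi_{P,Q}(\beta_0))$.*

*(b) Let $\kappa\le\Omega$ be strong, $\alpha<\kappa$, and $t$ a code. There is $\theta<\kappa$ such that every nonempty $B\subseteq(M|\kappa)^\omega$ which is $\Phi$-invariant from $t$ and some $u\in(M|\alpha)^\omega$ meets $(M|\theta)^\omega$.*

*(c) $\mathcal N^+\models\mathsf{ZF}$.*

*Proof.* (a) Let $w$ be the least Woodin cardinal above $\Omega$. The parameters $t,\vec A$ are given by a sequence $x:\omega\to Q|\Omega^+$. For $x$ in a $\mathrm{Col}(\omega,w)$-extension, the least $\beta<\delta$ whose span contains a witness in the symmetric extension depends only on that generic, by homogeneity. Since $\delta$ is inaccessible, $P$ has a bound $\beta_0>w$ on all possible values.

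An arbitrary $x$ becomes generic over an iterate $Q'$ of $Q$ obtained between $\Omega^+$ and $w$. The resulting witness lies in the span of $Q'$ at the image of $\beta_0$, which is contained in that of $Q$.

(b) We may assume $\alpha$ is a cut. Take $Q$ split at $\alpha$, with $\operatorname{ran}t\subseteq X_Q$ and $\kappa=\pi_Q(\bar\kappa)$. Let $\beta=\pi_{P,Q}(\beta_0)$. Let $Q'$ be the ultrapower of $Q$ by an extender on $\bar\kappa$ indexed above $\beta^+$, and put $\theta=\pi_{Q'}(\bar\kappa)<\kappa$.

Let $v=X_S\cap\alpha$ for any sufficiently large iterate $S$ of $P$. Lemma 3 gives iterates $Q_v,Q'_v$ whose ranges are the hulls of $X_Q\cup v$ and $X_{Q'}\cup v$. They are ultrapowers by the same extender, so
$$Q_v\text{ and }Q'_v\text{ agree, as pairs, up to the image of }\beta.\tag{3}$$
Choose $v$ so that $\operatorname{ran}u\subseteq X_{Q_v}$. By (a), a stack based on this common segment of $Q_v$ produces a member of $B$. Run the same stack on $Q'_v$. The image of $\bar\kappa$ under the common map on that segment is a cut of both last models. By Lemma 2(a), the member of $B$ lies in $(M|\theta)^\omega$.

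(c) Collection follows from (b) with $\kappa=\Omega$. Since $\operatorname{cf}(\Omega)>\omega$, it gives reflection to the levels of $N$, and hence Separation.

For Power Set, fix a cut $\alpha$ and a strong $\kappa$ with $\alpha<\kappa<\Omega$. It suffices to bound the codes needed for subsets $B=c(t)$ of $\alpha^\omega$. Form $Q,Q'$ as in (b). Let $\bar t$ enumerate $\pi_{Q'}[Q|\beta]$ together with $\pi_{Q'}(\beta)$. Its range lies in $M|\kappa$.

In $Q|\beta$ there is a $\mathrm{Col}(\omega,w)$-name for the relation "$\pi_Q\circ x\in c(\pi_Q\circ x')$", by Lemma 11. Thus $B\cap v^\omega$ is computed by genericity iterations of the local pair in (3). That pair is the collapse of the hull generated by $\bar t$ and $v$. So $B\cap v^\omega$ is computed from $\bar t$, $v$, and a real specifying the name and $\pi_Q^{-1}\circ t$.

This holds for all sufficiently large $v=\operatorname{ran}(\pi_{\mathcal U})\cap\alpha$, in any model from Lemma 11. Hence $\{t':c(t')=B\}$ is invariant from a code in $(M|\kappa)^\omega$, by a formula independent of $B$. Apply (b) at $\Omega$. ∎

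Ranks in the next two lemmas are computed in $N$. Call a cut $\kappa<\Omega$ *$\eta$-suitable* if $\eta<\kappa$, $V_\kappa=\bigcup_{\rho<\kappa}N_\rho$, and $N$ has no cofinal map $V_\eta\to\kappa$. The equality holds on a club. By Lemma 12(b), the $\rho$th cut in this club is suitable for any large enough strong $\rho<\Omega$.

**Lemma 13.** *Let $\kappa$ be $\eta$-suitable and $p\in N$. There is $X\in N$ with $V_\kappa\cup\{p\}\subseteq X\prec\mathcal N$ which, in $N$, is a surjective image of $V_\kappa$ and is closed under $V_\eta$-sequences.*

*Proof.* For an iterate $Q$ and inaccessible cuts $\gamma<\gamma'<\Omega$ of $Q$, consider the statement:

> Every nonempty set of codes definable in $\mathcal N$ from a sequence in $\pi_Q[Q|\gamma]$ meets $\mathrm{Sp}(Q,\gamma')$.

By Lemma 11 it is expressed in $Q$ by a fixed formula $\psi(\gamma,\gamma')$. Form $Q'$ as in Lemma 12(b), with an extender on $\Omega$. Then $\mathrm{Sp}(Q,\beta)\subseteq\mathrm{Sp}(Q',\beta)$ by Lemma 2(a). So $Q'\models\exists\gamma'\,\psi(\gamma,\gamma')$, and by elementarity $Q$ does too.

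Choose $Q$ so that $X_Q$ contains $\kappa$ and the range of a code for $p$. Choose an increasing sequence $\langle\gamma_i:i<\kappa\rangle\in X_Q$, starting above these, with $M\models\psi(\gamma_i,\gamma_{i+1})$. Let $Y=\mathrm{Hull}(X_Q\cup\kappa)$ and $Y_i=Y\cap M|\gamma_i$. Put
$$X_i=\{c(D(y,\gamma,x)):y\subseteq Y_i\text{ countable},\ \gamma\in Y_i,\ x\in\mathbb R\},\qquad X=\bigcup_{i<\kappa}X_i.$$
Since $\sup_i\gamma_i<\Omega$, the set $X$ is in $N$ and is a surjective image of $V_\kappa$ there.

Every countable subset of $Y$ lies in $X_H$ for an iterate $H$ of $Q$ with $X_H\subseteq Y$. When $i\in X_H$, the set $Y_i$ is generated by $\kappa$ and $X_H\cap M|\gamma_i$. So $X_i$, and any finitely many of its elements, are definable from a sequence in $X_H\cap M|\gamma_{i+1}$, for some such $H$.

By $\psi$ and Lemma 10(b), true existential statements about these parameters have witnesses in $X_{i+3}$. Thus $X\prec\mathcal N$, each $X_i\in X$, and $V_\kappa\cup\{p\}\subseteq X$.

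Let $f:V_\eta\to X$ be in $N$. Its range lies in some $X_i$, and $X$ contains a surjection $g:V_\kappa\to X_i$. Some $\rho<\kappa$ has $\operatorname{ran}f\subseteq g[V_\rho]$. The relation $\{(a,b)\in V_\eta\times V_\rho:f(a)=g(b)\}$ belongs to $V_\kappa$, so $f\in X$. ∎

**Lemma 14.** *There is a countably closed, cone homogeneous class forcing, definable in $\mathcal N$, which forces choice and preserves ZF in the language of $\mathcal N^+$.*

*Proof.* We use a collapse iteration in the style of Woodin [W], with full support at set stages and the direct limit at the end. Given $\mathbb P_\xi$, let $\nu$ be least such that $\mathsf{DC}_\nu$ fails in $N[G_\xi]$; stop if there is none. This $\nu$ is regular and uncountable, and homogeneity decides its value. Take $\eta$ least with $\mathbb P_\xi\times\nu\in V_\eta$, and the least $\eta$-suitable $\kappa$. Force with $\mathrm{Col}(\nu,V_\kappa^N)$, obtaining $H$.

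We check that $\mathsf{DC}_\nu$ now holds. Take $X$ from Lemma 13 containing a name for a given instance. By $\mathsf{DC}_{<\nu}$ and closure under $V_\eta$-sequences, $X[G_\xi]$ is closed under ${<}\nu$-sequences in $N[G_\xi]$. In particular it contains every condition of the collapse. So $X[G_\xi][H]$ is elementary and wellorderable. It is still closed under ${<}\nu$-sequences, since the collapse adds no short sequences of names. The required $\nu$-sequence can therefore be built from its elements.

The tail from stage $\xi$ is ${<}\nu$-closed, with unions as canonical lower bounds. So it preserves $\mathsf{DC}_{<\nu}$ and adds no ${<}\nu$-sequences. The cardinals $\nu$ strictly increase with the stage. The usual factoring argument now gives ZF in the expanded language, and $\mathsf{DC}_\nu$ for all $\nu$, hence choice. Cone homogeneity comes from the canonical isomorphisms between cones of each collapse. ∎

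Let $W=N[G]$, with $G$ generic over $V$. Add a global wellorder $\prec$ without adding sets. Let $\mathcal C$ consist of the classes definable with parameters in $(W,\mathcal N^+,G,\prec)$. Then $(W,\mathcal C)\models\mathsf{NGBC}$, and its $\omega$-sequences of ordinals lie in $N$. By homogeneity and (2),
$$\mathrm{Th}(W,\in,\xi)_{\xi<\Omega}\in X_P.\tag{4}$$

## 6. The embedding

Call a countable map *certified* if it belongs to a $\kappa$-system in $N$, for some strong $\kappa<\Omega$. This notion is definable in $\mathcal N^+$. Certified maps are good, by Lemma 8.

**Lemma 15.** *Let $e$ and $e^+$ be as in Lemma 9, with $e\restriction\alpha\in W$. Then $e^+\restriction\alpha^*\in W$, and all its countable restrictions are certified.*

*Proof.* Fix a strong $\kappa$ with $\alpha^*<\kappa<\Omega$. The locally good maps from countable subsets of $\kappa$ into $e^+(\kappa)$ form a set in $N$. Repeatedly delete those which cannot be extended, among the remaining maps, to cover some countable subset of $\kappa$. This process is absolute and ends with a $\kappa$-system in $N$. No countable restriction of $e^+$ is ever deleted. This proves the second assertion.

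If $\alpha$ is strong, then by (1) we compute $e^+\restriction\alpha^*$ from $e\restriction\alpha$ and $\vec A$. Suppose it is not. Fix a tight frame $(Q,R,S,\alpha)$, and put
$$z=X_R\cap M|\alpha^*,\qquad z'=X_{R'}\cap M|h(\alpha^*).$$
These sets and $h\restriction z$ are countable, so they belong to $W$.

For countable $u\subseteq\alpha$, the maps $e$ and $h$ determine in $W$ a morphism $\sigma:L_{z[u]}\to L_{z'[e[u]]}$. Let $L$ be any iterate of $L_{z[u]}$, obtained above the preimage of $\alpha$ and fixing it. Let $\tau$ be the least realization of all of $L$ over $z[u]$. Let $\tau'$ be the least realization of all of $\mathrm{Ult}(L,\sigma)$ over $z'[e[u]]$. We claim that these exist and that
$$e^+\tau=\tau'\sigma^L.\tag{5}$$

Suppose first that $\mathrm{Hull}(X_R\cup u)$ is the range of an iterate given by Lemma 3. The tree leading to $L$ then yields a tight frame. So (5) is the definition of its frame map, by Lemma 10(a).

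In general, enlarge $u$ to such a set and take the minimal copy of $L$. By the definition of realization, enlarging the base hull by ordinals below $\alpha$ gives a bijection between realizations, under which a least realization restricts to a least one. The same holds on the range side, below $h(\alpha)$. So (5) holds for all $u$.

Every $\xi<\alpha^*$ lies in the range of some such $\tau$. Indeed, take $T$ split at $\alpha$ over $R$ with $\xi\in X_T$, and use the local part of its tree as in Lemma 4. Thus (5) defines $e^+\restriction\alpha^*$ in $W$. ∎

**Proof of the theorem.** Let $P^\dagger$ be the $\omega$th iterate of $P$ by the measure on its least measurable cardinal. Let $\langle\mu_n\rangle$ be the critical sequence and $\alpha_0=\sup_n\mu_n$. Then $\pi_{P^\dagger}\restriction\alpha_0$ is the identity and $X_{P^\dagger}=K(\alpha_0)$. Copying this iteration along its first step gives a morphism $P^\dagger\to P^\dagger$ over $P$ sending $\mu_n$ to $\mu_{n+1}$. It induces a good map $e_0$ on $\alpha_0$ with critical point $\mu_0$.

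Put $\alpha_{i+1}=\alpha_i^*$, taking suprema at limits. In $(W,\mathcal C)$, define $e_i$ on $\alpha_i$ by recursion on $i<\Omega$.

* At limits, take unions.
* At $i+1$, consider the functions on $\alpha_{i+1}$ which extend $e_i$ and all of whose countable restrictions are certified. Among those whose range has the **least possible supremum**, take the $\prec$-least.

We verify from outside, by induction, that $e_i$ exists, is good, and has a tight frame with $\beta=\alpha_i$. At successors, Lemmas 9 and 15 supply a candidate, and Lemma 8 shows that the chosen one is good. At limits, goodness is Lemma 7. Only tightness remains.

Suppose $\operatorname{cf}(\alpha_i)=\omega$. This includes $i=0$ and all successors, by continuity of iteration maps at $\alpha^*$. Take a frame with $\beta=\alpha_i$ and $X_Q\cap\alpha_i$ cofinal in $\alpha_i$. Its map extends $e_i\restriction X_Q$, so it is tight.

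Suppose $\operatorname{cf}(\alpha_i)>\omega$. Take $R$ split at $\alpha_i$, with low part $Q$. Choose $k<i$ with $\operatorname{cf}(\alpha_k)=\omega$ and $X_Q\subseteq K(\alpha_k)$. By Lemma 3, enlarge $Q$ and $R$ so that also $X_Q\cap\alpha_k$ is cofinal in $\alpha_k$. Choose $S$ making $(Q,R,S,\alpha_i)$ a frame for $e_k$. It is tight for $e_k$. It is also a frame, with the same map $h$, for every $e_l$ with $k\le l\le i$.

We show that it stays tight. This is clear at limits. If it is tight for $e_l$, where $l<i$, then Lemma 9 gives $e_l^+(\alpha_i)=h(\alpha_i)$. By our choice of least supremum,
$$\sup e_{l+1}[\alpha_{l+1}]\ \le\ \sup e_l^+[\alpha_{l+1}]\ \le\ h(\alpha_i).$$
So it is tight for $e_{l+1}$, and eventually for $e_i$. This completes the induction.

Let $j=\bigcup_{i<\Omega}e_i\restriction\alpha_i$. Then $j\in\mathcal C$, its critical point is $\mu_0$, and it extends to an elementary map $K(\Omega)\to M$ fixing $X_P$. By (4),
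$$W\models\varphi(\vec\xi)\iff W\models\varphi(j(\vec\xi))$$
for all ordinals $\vec\xi<\Omega$. Let $F$ be the canonical definable surjection from the ordinals of $W$ onto $\mathrm{OD}^W$. Setting $j(F(\xi))=F(j(\xi))$ gives a well-defined truth-preserving map on $\mathrm{OD}^W$. Its restriction is a nontrivial elementary embedding $\mathrm{HOD}^W\to\mathrm{HOD}^W$.

Finally, let $a=F(\xi)$ and $\zeta<\omega_1$. Take an iterate $P'$ with $\xi\in X_{P'}\subseteq K(\Omega)$ whose least measurable cardinal exceeds $\zeta$. It has the same $M$ and $\mathcal N$. Its sequence $\vec A'$ is definable from $\vec A$ and a countable set, so it lies in $\mathcal C$. Run the construction with $P'$ in place of $P$. The resulting $j\in\mathcal C$ fixes $a$, and its critical point is the least measurable of $P'$, which lies in $(\zeta,\omega_1^W)$. ∎

The theorem leaves open whether Kunen's theorem needs choice. It does show that, if our hypothesis is consistent, Reinhardt cardinals cannot be refuted by proving that HOD is rigid, a route pointed out in [HKP].
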